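\documentclass[10pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\vol}{vol}
\let\emptyset\varnothing

\title{Two-Clique Covers for Minimal Elimination Orderings\\ in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Vertex elimination can turn a sparse graph into a union of large, overlapping cliques. An elimination ordering is \emph{minimal} if no other ordering creates a proper subset of its fill edges. The $\Oh(nm)$ time bound for finding such an ordering in a graph with $n$ vertices and $m$ edges dates from 1976. For general graphs it has been improved only in the dense range, to $\Oh(n^\omega\log n)$, by fast matrix multiplication. We give a deterministic combinatorial algorithm that runs in $\Oh(m\log n)$ time and $\Oh(m)$ space.

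The algorithm follows the approach of Ullah and Pothen of computing directly on a clique cover. For arbitrary covers, we show that the problem needs essentially quadratic time under the Strong Exponential Time Hypothesis. We avoid this barrier with \emph{two-clique covers}, which consist of two cliques of any size and a set of single edges. These covers can be split along minimal separators, at an amortized cost proportional to the smaller part.

As consequences, we compute a minimal triangulation with $f$ fill edges in $\Oh(m\log n+f)$ time, and all clique minimal separators of a graph of degeneracy $d$ in $\Oh(dm\log n)$ time. In contrast, testing whether a \emph{given} ordering is minimal requires $m^{2-o(1)}$ time under the same hypothesis.

\section{Introduction}

Many computations on graphs proceed by eliminating one vertex at a time. Sparse Cholesky factorization, exact inference in graphical models, and the construction of tree decompositions all have this form. Eliminating a vertex makes its remaining neighbors a clique, and the edges added in this way are the \emph{fill}. Minimizing the number of fill edges is NP-hard~\cite{Yan81}. The classical tractable goal is a \emph{minimal elimination ordering}, whose fill is minimal under inclusion. Adding this fill gives a \emph{minimal triangulation}, that is, an inclusion-minimal chordal supergraph; see the survey~\cite{Heg06}.

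Rose, Tarjan, and Lueker~\cite{RTL76} and Ohtsuki~\cite{Oht76} solved the problem in $\Oh(nm)$ time in 1976. Almost thirty years later, fast matrix multiplication led to the bounds $\Oh(n^{2.69})$, by Kratsch and Spinrad~\cite{KS06}, and $\Oh(n^\omega\log n)$, by Heggernes, Telle, and Villanger~\cite{HTV05}. Here $\omega\ge2$ is the matrix multiplication exponent. Near-linear algorithms are known for special classes, such as planar graphs and graphs of bounded degree~\cite{Dah98,Dah02}. To our knowledge, it has remained open whether sparse graphs admit a subquadratic algorithm, and whether dense graphs admit a near-quadratic one. We answer both questions affirmatively.

A fast algorithm cannot write down the fill. For example, a cubic expander has $\Theta(n)$ edges and linear treewidth, so each of its triangulations has $\Theta(n^2)$ edges. Ullah and Pothen~\cite{UP26} represent a graph by a \emph{clique cover} $\C$, a family of cliques that together contain all edges. They solve traversal, matching, and covering problems in time nearly linear in the \emph{total size} $\sigma(\C):=\sum_{C\in\C}|C|$, and they call such algorithms \emph{cover-parsimonious}. Since fill arrives in cliques, we apply this idea to the partially filled graphs that arise during the computation. Table~\ref{tab:results} lists the resulting bounds.

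\begin{table}[h]
\centering
\caption{Running times for graphs with $n$ vertices, $m$ edges, and degeneracy $d$. The number of fill edges in the output is $f$.}
\label{tab:results}
\smallskip
\begin{tabular}{@{}lll@{}}
\toprule
\textbf{Problem} & \textbf{Previous bounds} & \textbf{This paper}\\
\midrule
Minimal elimination ordering & $\Oh(nm)$~\cite{Oht76,RTL76}, $\Oh(n^\omega\log n)$~\cite{HTV05} & $\Oh(m\log n)$\\
Minimal triangulation & $\Oh(nm)$~\cite{Oht76,RTL76}, $\Oh(n^\omega\log n)$~\cite{HTV05} & $\Oh(m\log n+f)$\\
Clique minimal separators & $\Oh(nm)$~\cite{Lei93,Tar85}, $\Oh(n^\omega\log n)$~\cite{CD18} & $\Oh(dm\log n)$\\
\bottomrule
\end{tabular}
\end{table}

Two natural approaches are to let the fill cliques accumulate in a general cover, or to start from an arbitrary ordering and remove its redundant fill. Both meet a barrier under the Strong Exponential Time Hypothesis (SETH).

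\begin{theorem}\label{thm:hard}
Assume SETH, and fix $\varepsilon>0$.
\begin{enumerate}[label=(\alph*),nosep]
\item No algorithm finds a minimal elimination ordering of a graph given by an arbitrary clique cover $\C$ in $\Oh(\sigma(\C)^{2-\varepsilon})$ time.
\item Given a graph and an ordering $\alpha$, no $\Oh(m^{2-\varepsilon})$-time algorithm decides whether $\alpha$ is minimal, and none finds a minimal ordering whose fill is contained in that of $\alpha$.
\end{enumerate}
\end{theorem}

Our algorithm keeps only \emph{two} implicit cliques in each subproblem. It splits the subproblem along a minimal separator that lies between these cliques. Each part inherits one of the old cliques and receives the separator as its second clique. We find the separator by growing two connected sets, one from each clique, at comparable cost. The split may be very unbalanced, but its amortized cost depends only on the smaller part. This gives our main result.

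\begin{theorem}\label{thm:main}
Let $G$ be a graph with $n$ vertices, $m$ edges, and no isolated vertices. A minimal elimination ordering of $G$ can be computed deterministically in $\Oh(m\log n)$ time and $\Oh(m)$ space. The corresponding minimal triangulation can be listed in $\Oh(m+f)$ additional time, where $f$ is its number of fill edges.
\end{theorem}

This bound is within a logarithmic factor of the input size at every density. Computing a minimal ordering is also the first step in decomposing a graph by clique separators~\cite{Tar85}. We show that the separators can be found from the ordering without listing its fill.

\begin{theorem}\label{thm:sep}
All clique minimal separators of a connected graph of degeneracy $d$ can be listed in $\Oh(dm\log n)\subseteq\Oh(m^{3/2}\log n)$ time.
\end{theorem}

\paragraph{Organization.} Section~\ref{sec:prelim} fixes notation and states the facts we use about elimination. Section~\ref{sec:covers} develops two-clique covers and the search that splits them. Section~\ref{sec:algos} proves Theorems~\ref{thm:main} and~\ref{thm:sep}, and Section~\ref{sec:conc} lists remaining questions. Appendix~\ref{app:deferred} contains the proof of Theorem~\ref{thm:hard} and two deferred proofs. Appendix~\ref{app:related} discusses further related work.

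\section{Preliminaries}\label{sec:prelim}

Graphs are finite, simple, and undirected. The input $G=(V,E)$ has $n$ vertices and $m$ edges. Isolated vertices create no fill, so we assume that $G$ has none, and hence $n\le 2m$. For a vertex set $C$ in a graph $P$, let $N_P(C)$ be the set of vertices outside $C$ with a neighbor in $C$, and let $N_P[C]:=C\cup N_P(C)$. We write $C+v$ and $C-v$ for adding and removing one vertex. A component $C$ of $P-R$ is \emph{full} if $N_P(C)=R$. The set $R$ is a \emph{minimal separator} if it has at least two full components. The \emph{degeneracy} $d$ of $G$ is the largest minimum degree of a subgraph. It satisfies $d\le\sqrt{2m}$, and $G$ can be oriented in linear time so that all out-degrees are at most $d$.

Let $\alpha$ be an ordering of the vertices of $P$. Process the vertices in this order, each time making the later neighbors of the current vertex a clique. The result is the \emph{filled graph} $P_\alpha$. The ordering is \emph{perfect} if $P_\alpha=P$. A graph has a perfect ordering if and only if it is \emph{chordal}, meaning that its only induced cycles are triangles. A \emph{triangulation} of $P$ is a chordal supergraph on the same vertices, and its additional edges are its \emph{fill edges}. The graph $P_\alpha$ is a triangulation, and it is contained in every supergraph of $P$ for which $\alpha$ is perfect. Consequently, $\alpha$ is a minimal elimination ordering exactly when $P_\alpha$ is a minimal triangulation. We denote concatenation of orderings by juxtaposition.

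\begin{lemma}[\cite{RTL76}]\label{lem:rtl}
Let $P$ be a graph and $\alpha$ an ordering of its vertices.
\begin{enumerate}[label=(\alph*),nosep]
\item A triangulation $H$ of $P$ is minimal if and only if every fill edge is the unique chord of some $4$-cycle of $H$.
\item Distinct vertices $u,v$ are adjacent in $P_\alpha$ if and only if $P$ has a $u$--$v$ path whose internal vertices all precede both $u$ and $v$.
\item The graph $P_\alpha$ can be computed in time linear in its size.
\end{enumerate}
\end{lemma}

We work on a word RAM with $\Theta(\log n)$-bit words. A static dictionary on $m$ one-word keys, with constant query time and $\Oh(m)$ space, can be built deterministically in $\Oh(m\log m)$ time~\cite{HMP01}. We build one for $E$, so adjacency in $G$ can be tested in constant time. Using binary search instead costs one more logarithmic factor.

\section{Two-Clique Covers}\label{sec:covers}

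This section develops the subproblems used by the algorithm. Section~\ref{sub:pieces} defines them and shows how their solutions combine. Section~\ref{sub:repr} describes their representation, and Section~\ref{sub:search} gives the search that splits them.

\subsection{Pieces and Splits}\label{sub:pieces}

\begin{definition}[Piece]
A \emph{piece} is a triple $\Pi=(U,S,T)$ with $S,T\subseteq U\subseteq V$. Its \emph{graph} $P$ is obtained from $G[U]$ by making each of $S$ and $T$ a clique. Its vertices fall into four \emph{classes}:
\[
X:=S\setminus T,\qquad Y:=T\setminus S,\qquad Z:=S\cap T,\qquad W:=U\setminus(S\cup T).
\]
An ordering $\beta$ of $U\setminus S$ \emph{solves} $\Pi$ if $\beta$, followed by the vertices of $S$, is a minimal elimination ordering of $P$.
\end{definition}

Since $S$ is a clique and comes last, the order within $S$ does not affect the filled graph. Our goal is to solve $(V,\emptyset,\emptyset)$.

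\begin{definition}[Split]\label{def:split}
A \emph{split} of $\Pi$ is a partition of $U$ into sets $L_S,R,L_T$, where $R$ may be empty, such that
\begin{enumerate}[label=(\roman*),nosep]
\item $P$ has no edge between $L_S$ and $L_T$;
\item $S\subseteq L_S\cup R$ and $T\subseteq L_T\cup R$; and
\item each of $L_S$ and $L_T$ contains a nonempty set $C$ that is connected in $P$ and satisfies $R\subseteq N_P(C)$.
\end{enumerate}
Its \emph{children} are the pieces $\Pi_S:=(L_S\cup R,\,S,\,R)$ and $\Pi_T:=(L_T\cup R,\,R,\,T)$.
\end{definition}

By (ii), the vertices of $T$ that remain in $\Pi_S$ lie in $R$. The graph of $\Pi_S$ is therefore exactly $P[L_S\cup R]$ with $R$ made a clique, and likewise for $\Pi_T$. This is why a third clique is never needed. The next lemma adapts the known decomposition of minimal triangulations along minimal separators~\cite{KKS97,PS97} to orderings.

\begin{lemma}\label{lem:split}
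If $\beta_S$ solves $\Pi_S$ and $\beta_T$ solves $\Pi_T$, then $\beta_T\beta_S$ solves $\Pi$.
\end{lemma}
\begin{proof}
Let $H_S$ and $H_T$ be the filled graphs of the two solutions, and let $H:=H_S\cup H_T$. Then $H\supseteq P$, and $H$ has no edge between $L_S$ and $L_T$. Both $H_S$ and $H_T$ are induced subgraphs of $H$, because they meet in the clique $R$.

Let $\alpha$ be $\beta_T\beta_S$ followed by $S$. It lists $L_T$ first. The later neighbors in $H$ of a vertex of $L_T$ are its later neighbors in $H_T$, and those of any other vertex are its later neighbors in $H_S$. Thus $\alpha$ is perfect for $H$, and $H$ is a triangulation of $P$.

We verify the condition of Lemma~\ref{lem:rtl}(a) for a fill edge $uv$ of $H$. If $\{u,v\}\not\subseteq R$, then $uv$ is a fill edge in one child. It is the unique chord of a $4$-cycle there, and hence also in $H$. Suppose that $u,v\in R$. By (iii), $H-uv$ has a $u$--$v$ path with all internal vertices in $L_S$. A shortest such path forms an induced cycle with $uv$. Since $H$ is chordal, the path has one internal vertex $a\in L_S$. Similarly, $u$ and $v$ have a common neighbor $b\in L_T$. As $a$ and $b$ are nonadjacent, $uv$ is the unique chord of the cycle $a,u,b,v$.

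Hence $H$ is minimal. Since $P_\alpha$ is a triangulation contained in $H$, we have $P_\alpha=H$.
\end{proof}

We also use four reductions that do not split the piece.

\begin{lemma}\label{lem:reduce}
Let $\Pi=(U,S,T)$ be a piece with graph $P$.
\begin{enumerate}[label=(\alph*),nosep]
\item If $v\in U\setminus S$, the set $N_P[v]$ is a clique, and $\beta$ solves $(U-v,S,T-v)$, then $v\beta$ solves $\Pi$.
\item If $N_P[v]=S$, then every solution of $(U-v,S-v,T-v)$ solves $\Pi$.
\item If $T\subseteq S$ and $v\in W$, then every solution of $(U,S,\{v\})$ solves $\Pi$.
\item Suppose that $p\in X\cup Y$, that $S\cup T\subseteq N_P[p]$, and that $\beta$ solves $(U,S+p,T+p)$. Then $\beta$ solves $\Pi$ if $p\in X$, and $\beta p$ solves $\Pi$ if $p\in Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a) and (b), the smaller piece has graph $P-v$. In (a), eliminating $v$ first creates no fill. In (b), place $v$ last. All neighbors of $v$ lie in $S$, so by Lemma~\ref{lem:rtl}(b) no fill edge is incident to $v$. In both cases, the filled graph of the smaller piece is an induced subgraph of the filled graph of $\Pi$ and has the same fill edges. Lemma~\ref{lem:rtl}(a) now gives minimality. In (c) and (d), the graph of the piece does not change.
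\end{proof}

We call reduction (d) \emph{promoting} $p$. In the terminology of~\cite{UP26}, the vertex $p$ is admissible for the clique that does not yet contain it, and that clique is augmented by $p$.

\subsection{Representation}\label{sub:repr}

\begin{definition}[Two-Clique Cover]
An edge of $G[U]$ is \emph{open} in the piece $(U,S,T)$ if it is contained in neither $S$ nor $T$. A \emph{two-clique cover} of the piece consists of $S$, $T$, and a set $F$ of edges of $G[U]$ that includes every open edge. The edges in $F$ are called \emph{listed}. We write $\deg(v)$ for the number of listed edges at $v$, and $\vol(C):=\sum_{v\in C}\deg(v)$.
\end{definition}

Thus $\{S,T\}\cup F$ is a clique cover of $P$. Listed edges inside $S$ or $T$ are redundant, but we do not remove them. Within a piece, degrees always refer to $F$.

Each vertex has a \emph{record} holding its class, its degree, and a doubly linked list of its listed edges. The two copies of an edge point to each other. There is one exception: a vertex of $Z$ with degree zero may be \emph{hidden}, in which case nothing is stored for it. Hiding lets both children contain a large separator without our copying it. We keep a doubly linked list of the records in each class, and another of the records of degree zero.

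The records of positive degree in $X\cup Y$ are also kept in buckets indexed by $\lfloor\log_2\deg(v)\rfloor$. One word marks the nonempty buckets. Its value is less than $2n$, so a precomputed table of logarithms locates the highest nonempty bucket. A vertex $p$ in that bucket is a \emph{pivot}, and it satisfies
\begin{equation}\label{eq:pivot}
\deg(v)\le 2\deg(p)\qquad\text{for all } v\in X\cup Y.
\end{equation}
Creating or deleting a record or an edge, changing a class, and finding a pivot each take constant time.

\begin{lemma}\label{lem:cut}
Consider a split and a side $C\in\{L_S,L_T\}$ such that $R=N_P(C)$ and all vertices of $C$ have positive degree. Given $C$, the cover of $\Pi$ can be turned into covers of both children in $\Oh(\vol(C))$ time. The child containing $C$ receives the listed edges that meet $C$, and the other child receives the remaining listed edges.
\end{lemma}
\begin{proof}
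By symmetry, let $C=L_T$. Let $R'$ be the set of vertices outside $C$ joined to $C$ by a listed edge. Since $C\cap S=\emptyset$, every edge of $P$ that meets $C$ is listed or lies in $T$. Also $T\setminus C\subseteq R$. Therefore
\[
R=(T\setminus C)\cup R'.
\]

For $\Pi_T=(C\cup R,R,T)$, build a new cover from the listed edges that meet $C$, with records for $C\cup R'$ only. A vertex of $R\setminus R'$ lies in both cliques of this child and has degree zero there, so it may be hidden. Every open edge of $\Pi_T$ meets $C$ and is not contained in $T$, so it is listed. The new cover needs only $\Oh(1+\log\vol(C))$ buckets.

For $\Pi_S=(U\setminus C,S,R)$, modify the old cover in place. Delete $C$ and its listed edges, and add $R'$ to the second clique, which then equals $R$. Previously hidden vertices remain in both cliques. Since $T\setminus C\subseteq R$, every open edge of $\Pi_S$ was open in $\Pi$ and is still listed. Both constructions take $\Oh(\vol(C))$ time.
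\end{proof}

\subsection{Balanced Search}\label{sub:search}

Suppose that every record has positive degree, and let $p$ be a pivot. Splits and covers treat $S$ and $T$ symmetrically, so we describe the case $p\in X$. For $p\in Y$, exchange $S$ with $T$ and $X$ with $Y$ throughout this subsection.

The search grows disjoint sets $A$ and $B$ with no edge of $P$ between them, starting from $A=\{p\}$ and $B=\emptyset$. It stops when one set cannot grow. Running two searches together and paying for the smaller is a technique of Even and Shiloach~\cite{ES81}. Here the two searches also block each other, and this makes their common boundary a minimal separator.

\begin{definition}[Candidates and Prices]
The \emph{candidates} for $A$ are the vertices of $N_P(A)\setminus N_P[B]$. The \emph{candidates} for $B$ are the vertices of $(T\cup N_P(B))\setminus(B\cup N_P[A])$. The \emph{price} of a candidate $v$ for $C\in\{A,B\}$ is $\vol(C)+\deg(v)$ if $v\in W$, and $\vol(C)$ otherwise.
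\end{definition}

\begin{figure}[h]
\centering
\fbox{\begin{minipage}{5.6in}
\underline{\textsc{Search}$(\Pi,p)$}
\begin{enumerate}[itemsep=2pt]
\item Set $A\gets\{p\}$ and $B\gets\emptyset$.
\item Repeat:
\begin{enumerate}[nosep]
\item If $B$ has no candidate, return $B$.
\item Take a candidate $b$ for $B$. If its price is at most $\deg(p)$, add it to $B$. Otherwise, go to Step~3.
\end{enumerate}
\item Repeat:
\begin{enumerate}[nosep]
\item If one of $A$ and $B$ has no candidate, return that set.
\item Take one candidate for $A$ and one for $B$. Add the one of smaller price to its set, breaking ties arbitrarily.
\end{enumerate}
\end{enumerate}
\end{minipage}}
\caption{Finding a split from a pivot $p\in X$.}
\label{fig:search}
\end{figure}

Figure~\ref{fig:search} gives the procedure. The prices delay a vertex of $W$ with large degree until the other set has comparable volume. Vertices of $X\cup Y$ need no such delay, by~\eqref{eq:pivot}. Step~2 postpones reading the edges of $p$ itself. We call the search \emph{one-sided} if it returns in Step~2.

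\begin{lemma}\label{lem:search}
Let $C$ be the set returned by \textsc{Search}. If $C=\emptyset$, then the search is one-sided and $p$ can be promoted in $\Pi$. Otherwise, the sets $C$, $R:=N_P(C)$, and $U\setminus N_P[C]$ form a split with $A\subseteq L_S$ and $B\subseteq L_T$. If this split comes from a one-sided search, then $p$ can be promoted in $\Pi_S$.
\end{lemma}
\begin{proof}
By the definition of candidates, $A$ and $B$ remain disjoint and nonadjacent. Since $S\subseteq N_P[p]$, the set $B$ avoids $S$. While $B$ is empty, its candidates are the vertices of $T\setminus N_P[p]$, each of price zero. If there are none, then $C=\emptyset$ and $S\cup T\subseteq N_P[p]$, as claimed.

Otherwise, a vertex of $T$ enters $B$ before Step~3 begins. From then on $T\subseteq N_P[B]$, so $A$ avoids $T$. Each later vertex is adjacent to the set it joins, so both sets are connected in $P$.

Let $C'$ be the other of the two final sets. Then $C'\subseteq U\setminus N_P[C]$. Since $C$ has no candidate, $R\subseteq N_P(C')$. Let $L_S$ and $L_T$ be the sides containing $A$ and $B$, respectively. Conditions (i) and (iii) of Definition~\ref{def:split} hold. Condition (ii) follows from (i), because the clique $S$ meets $A$ and the clique $T$ meets $B$. If the search is one-sided, then $C'=\{p\}$, so $S\cup R\subseteq N_P[p]$.
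\end{proof}

We next bound the cost. Let $k$ be the number of edges of $G$ between $p$ and $Y$. All these edges are open, so $k\le\deg(p)$. If a split is found, let $e_S$ and $e_T$ be the numbers of listed edges that Lemma~\ref{lem:cut} gives to its children. Using the degrees and classes in $\Pi$, define
\[
\lambda:=2\min\{e_S,e_T\}+\vol(R\cap W).
\]

\begin{lemma}\label{lem:cost}
If \textsc{Search} returns $\emptyset$, it takes $\Oh(1+k)$ time. Otherwise $e_S,e_T\ge1$, and the search and the construction of both children together take $\Oh(\lambda+k)$ time if the search is one-sided, and $\Oh(\lambda)$ time if it is not.
\end{lemma}
\begin{proof}
We first describe the implementation. When a vertex joins a set, we scan its listed edges, mark their other endpoints as adjacent to that set, and append them to a queue for that set. The edges of $p$ are scanned only when Step~3 begins. In addition, $A$ has a cursor in the list $X$, and $B$ has a cursor in the list $Y$, as in the depth-first search of~\cite{UP26}. Every candidate occurs in the queue or the list of its set. To find one, we inspect the entries at the front of the queue and at the cursor, passing over those that are not candidates. Such an entry lies in its own set or in the closed neighborhood of the other set. It never becomes a candidate later.

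Each inspection takes constant time. Indeed, $A$ meets $S$ and avoids $T$. A vertex outside $A\cup S$ is therefore adjacent to $A$ exactly when a listed edge joins it to $A$. The marks decide this in Step~3, and an adjacency query to $p$ in $G$ decides it in Step~2. Adjacency to $B$ is needed only in Step~3 and is decided symmetrically.

The cursor in $Y$ passes only vertices of $B$ and vertices joined to $A$ by a listed edge. There are at most $k$ of the latter during Step~2, and at most $\vol(A)$ overall. Likewise, the cursor in $X$ passes at most $|A|+\vol(B)$ vertices. Since degrees are positive, $|A|\le\vol(A)$ and $|B|\le\vol(B)$. Including the removal of the marks and the work in Lemma~\ref{lem:cut}, the total time is
\[
\Oh(1+k+\vol(B))\ \text{ if the search is one-sided, and }\ \Oh(\vol(A)+\vol(B))\ \text{ otherwise.}
\]
This proves the claim when $\emptyset$ is returned.

It remains to bound the volumes when a split is found. All listed edges that meet $L_S$ go to $\Pi_S$, and all that meet $L_T$ go to $\Pi_T$. Hence $e_S,e_T\ge1$, and
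\begin{equation}\label{eq:vol}
\deg(p)\le\vol(L_S)\le 2e_S,\qquad \vol(B)\le\vol(L_T)\le 2e_T.
\end{equation}
A vertex of $W$ that is ever a candidate for $B$ is adjacent to $B$, so it ends in $L_T$ or in $R\cap W$. The same reasoning applies to $A$. At all times, therefore, candidates $a$ for $A$ and $b$ for $B$ satisfy
\begin{equation}\label{eq:price}
\operatorname{price}(a)\le 2e_S+\vol(R\cap W),\qquad
\operatorname{price}(b)\le 2e_T+\vol(R\cap W).
\end{equation}
No vertex of $Z$ is ever added. By~\eqref{eq:pivot}, adding a candidate leaves its set with volume at most the price of the candidate plus $2\deg(p)$.

In particular, $\vol(B)\le3\deg(p)$ throughout Step~2. For a one-sided search, \eqref{eq:vol} then gives $\vol(B)\le\min\{6e_S,2e_T\}\le3\lambda$.

If Step~3 is reached, some candidate for $B$ had price greater than $\deg(p)$. By~\eqref{eq:vol} and~\eqref{eq:price}, this implies $\deg(p)\le\lambda$. Both volumes are thus at most $3\lambda$ when Step~3 begins. Each vertex added in Step~3 has the smaller of two prices, which is at most $\lambda$ by~\eqref{eq:price}. Both volumes therefore remain at most $\lambda+2\deg(p)\le3\lambda$.
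\end{proof}

\section{Elimination Algorithms}\label{sec:algos}

This section assembles the ordering algorithm and applies it to clique separators.

\subsection{Minimal Elimination Ordering}

Figure~\ref{fig:order} describes the algorithm. The initial call is on $(V,\emptyset,\emptyset)$, with every edge of $G$ listed. Covers are modified in place, except for the new cover built in Lemma~\ref{lem:cut}. Orderings are linked lists, so concatenation takes constant time.

\begin{figure}[h]
\centering
\fbox{\begin{minipage}{5.9in}
\underline{\textsc{Order}$(U,S,T)$}
\begin{enumerate}[itemsep=2pt]
\item If some vertex $v$ has a record of degree zero, delete the record and do the following.
\begin{enumerate}[nosep]
\item If $v\in W\cup Y$, return $v$ followed by \textsc{Order}$(U-v,S,T-v)$.
\item If $v\in X$, return \textsc{Order}$(U-v,S-v,T)$.
\item If $v\in Z$, return \textsc{Order}$(U,S,T)$, with $v$ now hidden.
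\end{enumerate}
\item If $Y=W=\emptyset$, return the empty ordering.
\item If $Y=\emptyset$, let $Q$ be the set of hidden vertices, choose any $v\in W$, and return \textsc{Order}$(U\setminus Q,S\setminus Q,\{v\})$.
\item Choose a pivot $p$ and set $C\gets\textsc{Search}((U,S,T),p)$.
\item If $C=\emptyset$, return \textsc{Promote}$((U,S,T),p)$.
\item Construct the children $\Pi_S$ and $\Pi_T$ of the split given by $C$. Return \textsc{Order}$(\Pi_T)$ followed by \textsc{Order}$(\Pi_S)$. If the search was one-sided, use \textsc{Promote}$(\cdot,p)$ in place of \textsc{Order} for the child containing $p$.
\end{enumerate}
\underline{\textsc{Promote}$((U,S,T),p)$}
\begin{enumerate}[itemsep=2pt]
\item Set $\beta\gets\textsc{Order}(U,S+p,T+p)$.
\item Return $\beta$ if $p\in S$, and $\beta p$ otherwise.
\end{enumerate}
\end{minipage}}
\caption{Minimal elimination ordering using two-clique covers.}
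\label{fig:order}
\end{figure}

\begin{lemma}\label{lem:correct}
Algorithm \textsc{Order} terminates and solves its input piece.
\end{lemma}
\begin{proof}
Every recursive call lexicographically decreases the tuple consisting of $|U|$, $|W|$, $|X\cup Y|$, and the number of records. We use induction on this tuple.

A vertex $v$ of degree zero has closed neighborhood $\{v\}$, $T$, or $S$ in $P$, according as it lies in $W$, $Y$, or $X$. Steps~1(a) and~1(b) are thus justified by Lemma~\ref{lem:reduce}(a) and~(b). Step~1(c) changes only the representation. In Step~2, the graph is the clique $S$. In Step~3 we have $T\subseteq S$, so every hidden vertex has closed neighborhood $S$. This step applies Lemma~\ref{lem:reduce}(b) to each hidden vertex and then applies Lemma~\ref{lem:reduce}(c).

In Step~4, all records have positive degree and $Y\ne\emptyset$, so a pivot exists and Lemma~\ref{lem:search} applies. Steps~5 and~6 are then correct by Lemma~\ref{lem:reduce}(d) and Lemma~\ref{lem:split}.
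\end{proof}

\begin{lemma}\label{lem:time}
On $(V,\emptyset,\emptyset)$, Algorithm \textsc{Order} uses $\Oh(m\log n)$ time and $\Oh(m)$ space.
\end{lemma}
\begin{proof}
We sum the three terms of Lemma~\ref{lem:cost} over the tree of calls to \textsc{Order}.

\emph{The terms $\min\{e_S,e_T\}$.} A split partitions the listed edges, and no other step changes them. Charge one unit to each edge in the smaller part. Whenever an edge is charged, the number of listed edges in its piece falls by a factor of at least two. These terms therefore sum to at most $m\log_2m$.

\emph{The terms $\vol(R\cap W)$.} A vertex that belongs to $W$ in a call also belongs to $W$ in the parent call. For Step~3, this uses $T\subseteq S$. The vertices shared by the children of a split lie in $R$, and they belong to $W$ in neither child. Hence the calls in which a given vertex belongs to $W$ form a path from the root, and the vertex can lie in $R\cap W$ only in the last of them. Its degree there is at most its degree in $G$. These terms sum to at most $2m$.

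\emph{The terms $k$.} An edge that is open in a call is also open in the parent call. For a split, this follows from condition~(ii), and for Step~3 it follows from $T\subseteq S$. An edge with both endpoints in both children lies in $R$ and is open in neither. Hence the calls in which a given edge is open also form a path from the root. The term $k$ occurs only for a one-sided search. It counts open edges between $p$ and the clique that does not contain $p$, and the search is followed by the promotion of $p$. None of these edges is open in any subsequent call. Each edge is thus counted at most once, and these terms sum to at most $m$.

We now account for the remaining work. A search that returns $\emptyset$ has $k=|Y|\ge1$ if $p\in X$. If $p\in Y$, it places $p$ in the output, which happens once per vertex. This pays for the constant term in Lemma~\ref{lem:cost}. Each execution of Step~1 takes constant time and deletes a record, so we charge it to the creation of that record. Step~3 removes a vertex from $W$, so it is executed at most $n$ times. Removing $Q$ requires no work, since nothing is stored for it. The step also moves all records of $Z$ to $X$. We charge each move to the operation that last placed the record in $Z$, which occurred in a split or a promotion. Including the dictionary for $E$, the total time is $\Oh(m\log m)=\Oh(m\log n)$.

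For the space bound, apply Step~1 exhaustively to both children as soon as a split is made, and shorten the bucket array of a cover whenever its number of listed edges halves. Every waiting piece then occupies space linear in its listed edges, and these edge sets are disjoint. With tail calls replaced by loops, each pending call belongs to one of fewer than $m$ splits or holds one of the $n$ output vertices. The total space is $\Oh(m)$.
\end{proof}

Lemmas~\ref{lem:correct} and~\ref{lem:time}, together with Lemma~\ref{lem:rtl}(c), prove Theorem~\ref{thm:main}.

\subsection{Clique Minimal Separators}

\begin{definition}[Clique Minimal Separator]
A \emph{clique minimal separator} of $G$ is a minimal separator of $G$ that is also a clique of $G$.
\end{definition}

We rely on the following known characterization.

\begin{lemma}[see~\cite{BPS10}]\label{lem:bps}
Let $H$ be a minimal triangulation of a connected graph $G$. The clique minimal separators of $G$ are exactly the minimal separators of $H$ that are cliques of $G$.
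\end{lemma}

Fix an ordering $\alpha$, and let $H:=G_\alpha$. Let $M(v)$ be the set of later neighbors of $v$ in $H$. Let $D(v)$ be the component containing $v$ in the subgraph of $G$ induced by $v$ and all earlier vertices. By Lemma~\ref{lem:rtl}(b),
\begin{equation}\label{eq:M}
M(v)=N_G(D(v))=N_H(D(v)).
\end{equation}
In the \emph{elimination forest}, the parent of $v$ is the earliest vertex $q$ of $M(v)$, if $M(v)\ne\emptyset$. The subtree rooted at $v$ has vertex set $D(v)$, and the forest can be built from $G$ and $\alpha$ in $\Oh(m\log n)$ time~\cite{Liu90}. Since $M(v)$ is a clique of $H$, we have $M(v)\subseteq M(q)+q$. We call $v$ a \emph{tight} child if equality holds, that is, if $|M(v)|=|M(q)|+1$.

The next lemma is a standard property of elimination trees. Its proof, and that of the lemma following it, appear in Appendix~\ref{sub:proofs}.

\begin{lemma}\label{lem:tight}
If $G$ is connected, the minimal separators of $H$ are exactly the sets $M(v)$ for which $v$ has a parent and is not the unique tight child of that parent.
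\end{lemma}

\begin{lemma}\label{lem:count}
Given $G$ and $\alpha$, all sizes $|M(v)|$ can be computed in $\Oh(m\log n)$ time. The vertices $v$ for which $M(v)$ is a clique of $G$ can be listed, together with these cliques, in $\Oh(dm\log n)$ time.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Compute a minimal ordering by Theorem~\ref{thm:main}, and apply Lemma~\ref{lem:count}. The sizes identify the tight children. Keep the listed cliques that satisfy the condition of Lemma~\ref{lem:tight}. By Lemma~\ref{lem:bps}, they are exactly the clique minimal separators of $G$. There are at most $n$ of them, each with at most $d+1$ vertices, so sorting removes duplicates in $\Oh(dn\log n)$ time.
\end{proof}

\section{Conclusion}\label{sec:conc}

Minimal elimination orderings can be found in near-linear time, without listing the fill and without matrix multiplication. The algorithm uses its freedom to choose the triangulation in order to keep every subproblem in the form of a two-clique cover. Theorem~\ref{thm:hard} indicates that this freedom is needed, since the problem becomes quadratic under SETH when the allowed fill is prescribed.

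It remains open whether the factor $\log n$ can be removed. A second question concerns the amount of fill, for which minimality alone gives no useful bound. The vertex chosen in Step~3 of \textsc{Order} and the order of the candidates in \textsc{Search} are arbitrary. Can these choices be guided by nested dissection or minimum degree so that the fill is also small in practice?

\section*{AI Usage Disclosure}
This paper, including its proofs, was produced by an AI system (Claude). The algorithms have not been implemented, and no experiments are reported.

\appendix
\section{Deferred Details}\label{app:deferred}

\subsection{Hardness for General Covers and Prescribed Fill}

We reduce from the orthogonal vectors problem, stated in terms of sets. The input is a family $\U$ of $N$ subsets of a set $J$ with $|J|\le c\log N$, and the question is whether two members are disjoint. Under SETH, for every $\varepsilon>0$ there is a constant $c$ for which this cannot be decided in $\Oh(N^{2-\varepsilon})$ time~\cite{Wil05}.

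\begin{proof}[Proof of Theorem~\ref{thm:hard}]
We may assume that every element of $J$ is used. We may also assume that every member of $\U$ intersects some other member, since a violation is detected in linear time and answers the question. Let $I$ be the incidence graph between $\U$ and $J$. It has $\Oh(N\log N)$ edges.

(a) Let $\Gamma$ be the intersection graph of $\U$. The sets $N_I(j)$, for $j\in J$, form a clique cover of $\Gamma$ with total size $\Oh(N\log N)$. A complete graph with one edge removed is chordal. Hence a minimal triangulation of $\Gamma$ is complete if and only if $\Gamma$ is complete, that is, if and only if no two members are disjoint.

Given a minimal ordering $\beta$ of $\Gamma$, order $I$ by listing $J$ and then $\beta$. Eliminating $J$ turns $I$ into $\Gamma$, so $\Gamma_\beta$ has $\sum_{u\in\U}|M(u)|$ edges. Lemma~\ref{lem:count} computes this sum in $\Oh(N\log^2N)$ time, and comparing it with $\binom N2$ answers the question.

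(b) Obtain $G$ from $I$ by adding a vertex $z$ adjacent to all of $\U$. Let $\alpha$ list $J$, then $z$, and then $\U$. Its fill consists of all $\binom N2$ pairs in $\U$. If $u,u'\in\U$ share an element $j$, then $uu'$ is the unique chord of the cycle $z,u,j,u'$. If they are disjoint, their common neighbors in $G_\alpha$ form the clique $(\U\setminus\{u,u'\})+z$, so $uu'$ is the unique chord of no $4$-cycle. By Lemma~\ref{lem:rtl}(a), $\alpha$ is minimal exactly when no two members are disjoint.

Finally, a minimal ordering whose fill is contained in that of $\alpha$ has $\binom N2$ fill edges exactly when $\alpha$ is minimal. Lemma~\ref{lem:count} counts these edges in $\Oh(N\log^2N)$ time. Thus each of the algorithms excluded by the theorem would solve orthogonal vectors in $\Oh(N^{2-\varepsilon'})$ time, for some $\varepsilon'>0$ independent of $c$.
\end{proof}

\subsection{Deferred Proofs}\label{sub:proofs}

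\begin{proof}[Proof of Lemma~\ref{lem:tight}]
Let $v$ have parent $q$. By~\eqref{eq:M}, $D(v)$ is a full component of $H-M(v)$. If $v$ is not tight, take $x\in M(q)\setminus M(v)$. This vertex lies outside $D(v)$ and is adjacent in $H$ to all of $M(v)$, so it belongs to a second full component. If $v$ and a sibling $v'$ are both tight, then $M(v')=M(v)$, and $D(v')$ is a second full component.

Conversely, let $R$ be a minimal separator of $H$, and let $r$ be its earliest vertex. Suppose that a full component contains a vertex later than $r$. Follow a path from $r$ through this component to the first such vertex. Since $H_\alpha=H$, Lemma~\ref{lem:rtl}(b) shows that this vertex lies in $M(r)$. As $M(r)$ is a clique, at most one full component contains a vertex later than $r$.

Every other full component precedes all of $R$. If $v$ is its last vertex, it is therefore the component containing $v$ in the subgraph of $H$ induced by $v$ and all earlier vertices. By~\eqref{eq:M} it equals $D(v)$, so $M(v)=R$ and $v$ is a child of $r$. If there are two such components, they give siblings with the same set $M(\cdot)$, and neither is the unique tight child. If there is only one, then another full component contains a vertex of $M(r)\setminus R$, so $v$ is not tight.
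\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Partition the elimination forest into paths by joining every internal vertex to a child with a largest subtree. The ancestors of any vertex meet $\Oh(\log n)$ of these paths. Process each path from bottom to top, maintaining a set $D$ and a linked list of $M:=N_G(D)$. On reaching $v$, insert into $D$ the vertex $v$ and the subtrees of its children off the path. Then $D=D(v)$ and $M=M(v)$. Undo all changes when the path is finished.

Inserting a vertex into $D$ requires one scan of its edges. Each vertex is inserted $\Oh(\log n)$ times, so the total time and the total number of changes to $M$ are $\Oh(m\log n)$. This gives all sizes $|M(v)|$.

To test for cliques, we also maintain the number of edges in $G[M]$. Orient $G$ with out-degrees at most $d$, and store at every vertex the number of its in-neighbors in $M$. When $x$ enters or leaves $M$, its counter and one scan of its out-neighbors give the number of its neighbors in $M$. The same scan updates the counters of those out-neighbors. Each change thus takes $\Oh(d)$ time. The set $M(v)$ is a clique exactly when it spans $\binom{|M(v)|}{2}$ edges. In that case it has at most $d+1$ vertices and is copied in $\Oh(d)$ time.
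\end{proof}

\section{Additional Related Work}\label{app:related}

\subsection{Related Work on Minimal Triangulations}

Further $\Oh(nm)$-time algorithms include MCS-M~\cite{BBHP04} and LB-Triang~\cite{BBHSV06}. Kloks, Kratsch, and Spinrad~\cite{KKS97} and Parra and Scheffler~\cite{PS97} showed how minimal triangulations arise from completing minimal separators into cliques. Lemma~\ref{lem:split} is an instance of their principle.

The closest algorithm to ours is that of Heggernes, Telle, and Villanger~\cite{HTV05}, which also grows connected sets and recurses along minimal separators. It obtains logarithmic recursion depth by completing many separators at once, and it computes the resulting edges by matrix multiplication. We complete one separator at a time, keep it implicit, and allow the recursion to be deep.

Removing redundant fill from a given ordering was studied by Blair, Heggernes, and Telle~\cite{BHT01}, Dahlhaus~\cite{Dah97}, and Peyton~\cite{Pey01}. By Theorem~\ref{thm:hard}(b), the $\Oh(nm)$ bound of~\cite{Dah97} is essentially optimal for sparse graphs under SETH. Coudert and Ducoffe~\cite{CD18} compute clique separators from a given minimal triangulation, and they obtain near-linear bounds for planar, bounded-degree, and bounded-treewidth graphs. Theorem~\ref{thm:sep} gives such a bound for all graphs of bounded degeneracy.

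\subsection{Related Work on Clique Representations}

Storing elimination graphs as unions of cliques is standard in minimum degree codes~\cite{GL89}. Cummings, Fahrbach, and Fatehpuria~\cite{CFF21} proved a conditional quadratic lower bound for exact minimum degree orderings. Their proof rests on the difficulty of deciding whether a union of cliques is complete, and Theorem~\ref{thm:hard} uses the same obstruction. The sizes $|M(v)|$ in Lemma~\ref{lem:count} are Cholesky column counts, for which a faster algorithm is known~\cite{GNP94}.

Ullah and Pothen~\cite{UP26} construct covers of an input graph and design algorithms whose cost is governed by the cover. They do not consider elimination orderings. From their work we take this cost model, the use of one cursor per clique during a traversal, and the augmentation of a clique by an admissible vertex. Our covers change during the computation, and a single split must often take much less time than reading the cover. The restriction to two cliques, the hidden vertices, and the priced search make this possible.

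\end{document}
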